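\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ab}{\mathrm{ab}}

\title{The metabelian Galois group of a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global function field of characteristic $p$. We prove that $K$ is determined up to isomorphism by the maximal metabelian quotient of its absolute Galois group. A much smaller quotient is enough: for a single prime $\ell\neq p$, it suffices to know the Galois group over $K$ of the field obtained by adjoining $\mu_\ell$ to the maximal abelian extension of degree prime to $p$, and then extracting $\ell$-th roots once. We also prove, for every $m\geq 1$, that an isomorphism of $(m+1)$-step solvable Galois groups is induced by a field isomorphism at level $m$.
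\end{abstract}

\section{Introduction}

Let $K$ be a global function field of characteristic $p$. Consider the tower of maximal abelian extensions and its Galois groups:
$$K^{(0)}=K,\qquad K^{(m+1)}=(K^{(m)})^{\ab},\qquad G_K^m=\Gal(K^{(m)}/K)\,.$$
The absolute Galois group determines $K$, whereas the abelian group $G_K^1$ does not. We determine how many steps of the tower are needed: the answer is two. Moreover, only a small part of the second step is used.

Write $K^{\ab,p'}$ for the maximal abelian extension of $K$ of degree prime to $p$. For a prime number $\ell\neq p$, we call a Galois extension $\Omega/K$ \emph{$\ell$-admissible} if $\Omega$ contains $K^{\ab,p'}$ and all $\ell$-th roots of the elements of $\Omega\cap K^{\ab}$. The field $K^{(2)}$ is an example, and the smallest example is
$$\Omega=F\big(\sqrt[\ell]{F^\times}\big)\qquad\text{where}\qquad F=K^{\ab,p'}(\mu_\ell)\,.$$
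Our results are the following:

\begin{thm}\label{intro1}
Let $K$ and $L$ be global function fields, and let $\ell$ be a prime number different from their characteristics. Let $\Omega_K/K$ and $\Omega_L/L$ be $\ell$-admissible. If the profinite groups $\Gal(\Omega_K/K)$ and $\Gal(\Omega_L/L)$ are isomorphic, then $K\simeq L$. In particular, $G_K^2\simeq G_L^2$ implies $K\simeq L$.
\end{thm}

\begin{thm}\label{intro2}
Let $K$ and $L$ be global function fields, let $m\geq 1$, and let $\sigma:G_K^{m+1}\to G_L^{m+1}$ be an isomorphism of profinite groups. There is a field isomorphism $\tau:K^{(m)}\to L^{(m)}$ with $\tau(K)=L$ such that the isomorphism $G_K^m\to G_L^m$ induced by $\sigma$ is $g\mapsto \tau g\tau^{-1}$. The restriction of $\tau$ to $K^{(m-1)}$ is unique.
\end{thm}

The proofs rest on two facts. The first concerns the action of $A=\Gal(F/K)$ on the Kummer group $F^\times/F^{\times\ell}$, where $F=\Omega\cap K^{\ab}$. For a closed subgroup $B\simeq \Z_\ell$ of $A$ we have
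$$H^1(B,F^\times/F^{\times \ell})\neq 0\quad\Longleftrightarrow\quad B\text{ meets a decomposition group non-trivially}\,,$$
and the decomposition group can be read off from the action of $A$ on this cohomology group. The second fact is that the addition of $K$ can be recovered from valuations and residues which are known only on a subgroup of $K^\times$ whose index is a power of $p$. No extension of the constant field is needed for this. That matters here, because the first fact provides decomposition groups only in the abelianized Galois group of $K$ itself.

The subject originates with Neukirch \cite{Neukirch}, who worked with number fields and detected the places by means of Brauer groups. Uchida proved that the absolute Galois group determines a number field \cite{Uchida1} and a global function field \cite{Uchida2}. For function fields, Sa\"idi and Tamagawa showed that one may pass to the geometrically prime-to-$p$ quotient \cite{ST1}, and even discard suitable further sets of primes \cite{ST2}; these quotients are not solvable. They also proved that a number field is determined by its $3$-step solvable Galois group, and that its $m$-step solvable closure is determined by the $(m+3)$-step solvable group if $m\geq 2$, see \cite{ST3}. Their local theory recovers the decomposition groups at level $m$ from the group at level $m+2$, so it does not apply to the metabelian quotient. Solvable quotients of fundamental groups of affine curves were studied by Yamaguchi \cite{Yamaguchi}. At the first level, de Smit and Solomatin \cite{dSS} classified the groups $G_K^1$, and Cornelissen, de Smit, Li, Marcolli and Smit \cite{CdSLMS} recovered a global field from $G_K^1$ together with additional data such as the $L$-series of its characters. We know of no earlier result that recovers a function field from its metabelian Galois group alone.

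We use several ideas from these works. The role of the Brauer group comes from \cite{Neukirch}. Recovering $K^\times$ as the kernel of the reciprocity map, and then the addition from valuations and residues, is the strategy of \cite{Uchida2}. The ambiguity by a finite $p$-group already appears in \cite{ST1}. We resolve it by combining the inequality of Stothers and Mason \cite{Mason} with a colouring argument, in the spirit of the work of Bergelson and Shapiro on subgroups of finite index \cite{BS}.

Section~\ref{prelim} recalls what we need on abelian extensions. In section~\ref{index} we recover the addition from a subgroup of finite index. In section~\ref{local} we characterize the decomposition groups. In section~\ref{final} we prove the two theorems and give some examples.

\subsection*{Notation}

The constant field of $K$ is $\F_q$. For a place $v$ we write $K_v$ for the completion, $k_v$ for the residue field, $U_v$ for the group of principal units of $K_v$, and $\deg v=[k_v:\F_q]$. The residue of $f$ at $v$ is $f(v)$. We write $G_E$ for the absolute Galois group of a field $E$. The map $\deg:G_K^{\ab}\to\hat\Z$ is defined by the condition that $g$ acts on $\bar\F_q$ as the $(\deg g)$-th power of the $q$-Frobenius. For a profinite abelian group $A$ and a prime number $r$, we denote by $A(r)$ the pro-$r$ part, and we set $A'=\prod_{r\neq p}A(r)$. Subgroups of profinite groups are closed, and homomorphisms between profinite groups are continuous.

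\section{Abelian extensions}\label{prelim}

We use the following results of class field theory, see \cite[ch.~VII, VIII and X]{AT} and \cite[ch.~VIII and IX]{NSW}. Completions are taken with respect to the open subgroups of finite index.

\begin{thm}\label{CFT}
Let $C_K$ be the id\`ele class group of $K$.
\begin{enumerate}
\item The reciprocity map identifies $C_K$ with the subgroup of $G_K^{\ab}$ consisting of the elements of degree in $\Z$, and it identifies $G_K^{\ab}$ with the profinite completion of $C_K$. A uniformizer at $v$ has degree $\deg v$.
\item The decomposition group $D_v\subseteq G_K^{\ab}$ is the profinite completion of $K_v^\times$. For every finite set $S$ of places, the map $\prod_{v\in S}D_v\to G_K^{\ab}$ is injective.
\item If $E/K$ is a finite Galois extension, then $H^1(\Gal(E/K),C_E)=0$.
\item The local invariants give an exact sequence
$$0\to \Br(K)\to\bigoplus_v\Q/\Z\to\Q/\Z\to 0\,.$$
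Restriction to a finite separable extension multiplies each local invariant by the local degree.
\end{enumerate}
\end{thm}

The second assertion is dual to the theorem of Grunwald and Wang. By Chebotarev's theorem, a finite abelian extension of $K$ is determined by the places that split completely in it. In particular, the groups $D_v$ generate $G_K^{\ab}$ topologically.

Let $J_K$ be the quotient of the id\`ele group by $\prod_v U_v$. It is the restricted product of the groups $K_v^\times/U_v\simeq\Z\times k_v^\times$ with respect to the subgroups $k_v^\times$. Thus $J_K$ has no $p$-torsion, and $K^\times$ embeds in it. Since $U_v$ is a pro-$p$ group, the reciprocity map induces a homomorphism $J_K\to (G_K^{\ab})'$.

\begin{lem}\label{structure}
The following holds:
\begin{enumerate}
\item For a prime $r\neq p$ we have $D_v(r)\simeq\Z_r\times k_v^\times(r)$, and every homomorphism $G_K^{\ab}\to\Z_r$ is a $\Z_r$-multiple of the $r$-component of $\deg$.
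\item The kernel $R_K$ of $J_K\to (G_K^{\ab})'$ contains $K^\times$, and $R_K/K^\times$ is a finite $p$-group.
\end{enumerate}
\end{lem}
\begin{proof}
The structure of $D_v(r)$ follows from that of $K_v^\times$. We have $J_K/K^\times\simeq \Z\times C^0$, where $C^0$ is the subgroup of degree zero. The profinite group $C^0$ is an extension of the finite divisor class group of degree zero by $(\prod_v k_v^\times)/\F_q^\times$. The latter group has dense torsion, so $C^0$ has no non-zero homomorphism to $\Z_r$. It also has order prime to $p$, so $C^0(p)$ is finite. As $(G_K^{\ab})'\simeq\hat\Z'\times (C^0)'$, the first assertion follows and we get $R_K/K^\times=C^0(p)$.
\end{proof}

For a profinite set $X$, let $\mathcal C(X)$ be the group of locally constant functions $X\to\Z/\ell$.

\begin{lem}\label{brauer}
Let $E/K$ be an abelian extension whose degree is divisible by $\ell^\infty$. Let $S$ be the set of places of $K$ whose local degree in $E$ is not divisible by $\ell^\infty$, and let $X_v$ be the profinite set of places of $E$ above $v$. There is an isomorphism of $\Gal(E/K)$-modules
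$$\Br(E)[\ell]\simeq\bigoplus_{v\in S}\mathcal C(X_v)\,.$$
\end{lem}
\begin{proof}
Write $E$ as an increasing union of finite extensions $E_i/K$. Let $X_{v,i}$ be the set of places of $E_i$ above $v$, and let $d_{v,i}$ be their common local degree over $K$. By theorem~\ref{CFT} we have exact sequences of Galois modules
$$0\to\Br(E_i)[\ell]\to\bigoplus_v\mathcal C(X_{v,i})\to\Z/\ell\to 0\,.$$
We pass to the direct limit. For $j\geq i$ the transition map on the last term is multiplication by $[E_j:E_i]$, so this term has limit zero. On the summand of index $v$ the transition map is the pull-back of functions multiplied by $d_{v,j}/d_{v,i}$. For $v\notin S$ the limit is therefore zero. For $v\in S$ the $\ell$-part of $d_{v,i}$ is eventually constant. Dividing the functions at level $i$ by the prime-to-$\ell$ part of $d_{v,i}$ then turns the transition maps into pull-backs, and the limit is $\mathcal C(X_v)$.
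\end{proof}

\begin{lem}\label{unique}
Let $j_1,j_2:K\to L$ be embeddings of global function fields such that $L$ is separable over both images. If they induce the same map from the places of $L$ to the places of $K$, then $j_1=j_2$.
\end{lem}
\begin{proof}
Let $S$ be a finite non-empty set of places of $K$ containing those that ramify for $j_1$ or for $j_2$. If $f$ vanishes at every place of $S$, then $j_1(1+f)$ and $j_2(1+f)$ have the same divisor. Their quotient is a constant with value $1$ at the places above $S$, so $j_1(f)=j_2(f)$. Every element of $K$ is a quotient of two such functions $f$.
\end{proof}

\section{Subgroups of finite index}\label{index}

In this section $P>1$ is a power of $p$, and $H$ is a subgroup of $K^\times$ of finite index which contains the $P$-th powers. For a non-constant $x\in K$, let $h(x)$ be the degree of its divisor of poles. Let $n(x)$ be the sum of the degrees of the places at which $x$ takes one of the values $0,1,\infty$, each place being counted once.

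\begin{lem}\label{colouring}
Let $v$ be a place of $K$, and let $c\in k_v\setminus\{0,1\}$. There is a non-constant $x\in K$ such that
$$x\in H,\qquad 1-x\in H,\qquad x(v)=c,\qquad n(x)>h(x)\,.$$
\end{lem}
\begin{proof}
Let $K_0\subset K$ be the subfield of $P$-th powers, with the $v$-adic topology. It has no isolated points, and its residue field at $v$ is $k_v$ because $k_v$ is perfect. Choose $c_0\in K_0$ with residue $c$. Choose also $z\in K$ which is not a $p$-th power, so that $dz\neq 0$.

Colour each $t\in K_0$ with the class of $z-t$ in $K^\times/H$. A finite union of nowhere dense sets is nowhere dense, so some colour class $T$ is dense in a ball $W$ of $K_0$. Fix $t_2\in T\cap W$, and let $t_1\in T\cap W$ be different from $t_2$ but very close to it. The point $t_2+c_0(t_1-t_2)$ lies in $W$. Approximating it, we find $t_3\in T$ such that
$$a:=\frac{t_3-t_2}{t_1-t_2}$$
is a unit at $v$ with residue $c$. Both $a$ and $1-a$ belong to $K_0^\times\subseteq H$. Since $a(z-t_1)+(1-a)(z-t_2)=z-t_3$, we may set
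$$x=a\cdot\frac{z-t_1}{z-t_3}\,,\qquad 1-x=(1-a)\cdot\frac{z-t_2}{z-t_3}\,.$$
These two elements belong to $H$, because $t_1,t_2,t_3$ have the same colour. If $\ord_v(t_1-t_2)>\ord_v(z-t_2)$, then the quotients of the $z-t_i$ have residue $1$, and hence $x(v)=c$. The elements of $K_0$ have differential zero, so
$$dx=a\cdot\frac{t_1-t_3}{(z-t_3)^2}\,dz\neq 0\,,\qquad \ord_v(dx)=\ord_v(t_1-t_2)+\ord_v(dz)-2\ord_v(z-t_2)\,.$$
Let $g$ be the genus of $K$. By taking $t_1$ close enough to $t_2$ we may ensure that $\ord_v(dx)\geq 2g$.

We now compute the degree of the divisor of $dx$. At a zero of $x$ or of $1-x$ of order $e$, the order of $dx$ is at least $e-1$. At a pole of $x$ of order $e$ it is at least $-e-1$. At all other places, which include $v$, it is non-negative. Therefore
$$2g-2\;\geq\; h(x)+h(x)-h(x)-n(x)+\ord_v(dx)\,,$$
and this gives $n(x)\geq h(x)+2$.
\end{proof}

\begin{thm}\label{additive}
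Let $L$ be a global function field whose constant field has $q$ elements, and let $v\mapsto\tilde v$ be a degree-preserving bijection from the places of $K$ to those of $L$. Let $\Psi:H\to L^\times$ be a homomorphism, and for every $v$ let $\psi_v:k_v^\times\to k_{\tilde v}^\times$ be a group isomorphism. Suppose that for all $f\in H$ and all $v$ we have
$$\ord_{\tilde v}\Psi(f)=\ord_v f\,,\qquad\text{and}\qquad \Psi(f)(\tilde v)=\psi_v(f(v))\quad\text{whenever }\ord_v f=0\,.$$
Then $\Psi$ extends to a field embedding $K\to L$.
\end{thm}
\begin{proof}
Being a group isomorphism, $\psi_v$ maps $-1$ to $-1$. Let $x$ be non-constant, and suppose that $x$ and $y=1-x$ belong to $H$ and that $n(x)>h(x)$. We claim that
$$w:=\Psi(x)+\Psi(y)-1$$
is zero. If $x$ vanishes at $v$, then $y(v)=1$, so $w$ vanishes at $\tilde v$. The same holds if $y$ vanishes at $v$. If $x$ has a pole of order $e$ at $v$, then $y/x$ has residue $-1$ at $v$. Hence $\Psi(y)/\Psi(x)$ has residue $-1$ at $\tilde v$, and $\ord_{\tilde v}w\geq 1-e$. At the remaining places $w$ is regular. If $w$ were non-zero, its divisor would thus have degree at least $n(x)-h(x)>0$, which is impossible.

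We apply the claim to the element $x$ given by lemma~\ref{colouring} and take residues at $\tilde v$. This yields
$$\psi_v(c)+\psi_v(1-c)=1\qquad\text{for all } c\in k_v\setminus\{0,1\}\,.$$
Setting $\psi_v(0)=0$ and using multiplicativity, we deduce that $\psi_v$ is a field isomorphism.

Let $K_0$ be the field of $P$-th powers, and set $\Psi(0)=0$. For $f_1,f_2\in K_0$, the function $\Psi(f_1+f_2)-\Psi(f_1)-\Psi(f_2)$ vanishes at almost all places, so it is zero. Consequently
$$\tau(f):=\Psi(f^P)^{1/P}$$
defines a field embedding of $K$ into the perfect closure of $L$, which agrees with $\Psi$ on $H$. The subfield $K_1=\tau^{-1}(L)$ contains $H$, and in particular it is infinite. If there were some $z\in K\setminus K_1$, the elements $z-t$ with $t\in K_1$ would lie in distinct classes modulo $K_1^\times$. This contradicts the finiteness of the index of $H$. Hence $\tau(K)\subseteq L$.
\end{proof}

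\section{Locating the decomposition groups}\label{local}

Let $\Omega/K$ be $\ell$-admissible, and let $G=\Gal(\Omega/K)$. Write $N$ for the closed commutator subgroup of $G$ and $F=\Omega\cap K^{\ab}$ for its fixed field. The group $A=G/N=\Gal(F/K)$ is a quotient of $G_K^{\ab}$ by a pro-$p$ subgroup, so we have $A'=(G_K^{\ab})'$. We keep the notation $D_v$ for the decomposition group of $v$ in $A$. The field $F$ contains $\mu_\ell$, and we let $\chi_\ell:A\to(\Z/\ell)^\times$ be the cyclotomic character.

\subsection{The action on the Kummer group}

\begin{defi}
For a subgroup $B\simeq\Z_\ell$ of $A$ we define the $A$-module
$$V(B)=H^1\big(B,H^1(N,\Z/\ell)\big)\,.$$
If $V(B)\neq 0$, we let $Z(B)$ be the group of the elements of $A$ that act on $V(B)$ as scalars.
\end{defi}

These objects depend only on the profinite group $G$, on $\ell$ and on $B$.

\begin{thm}\label{V}
Let $B\simeq\Z_\ell$ be a subgroup of $A$.
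\begin{enumerate}
\item There is at most one place $v$ with $B\cap D_v\neq 1$. Such a place exists if and only if $V(B)\neq 0$.
\item If $B\cap D_v\neq 1$, then $Z(B)=B\cdot D_v$, and $a\in Z(B)$ acts on $V(B)$ as $\chi_\ell(a)^{-1}$.
\end{enumerate}
\end{thm}
\begin{proof}[Proof of 1.]
Two non-trivial subgroups of $B$ have non-trivial intersection. By theorem~\ref{CFT} the groups $D_v(\ell)$ for distinct places have trivial intersection, so there is at most one $v$ as in the statement.

Let $E\subseteq F$ be the fixed field of $B$. By Kummer theory, $\Omega$ contains every cyclic extension of $F$ of degree $\ell$, hence $H^1(N,\Z/\ell)=H^1(G_F,\Z/\ell)$. Every group $D_v(\ell)$ is infinite, so lemma~\ref{brauer} gives $\Br(F)[\ell]=0$. As $\mu_\ell\subset F$, this means that $H^2(G_F,\Z/\ell)=0$. The group $B=G_E/G_F$ has cohomological dimension $1$. The Hochschild--Serre spectral sequence therefore gives an isomorphism
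$$V(B)\simeq H^2(G_E,\Z/\ell)\,,$$
which is compatible with conjugation by $G_K$. The pro-$\ell$ group $B$ acts trivially on $\mu_\ell$, so $\mu_\ell\subset E$. We obtain an isomorphism of $A$-modules
$$V(B)\simeq\Br(E)[\ell]\otimes\chi_\ell^{-1}\,.$$

The degree $[E:K]=[A:B]$ is divisible by $\ell^\infty$, because $A$ contains a subgroup isomorphic to $\Z_\ell^2$ by theorem~\ref{CFT}. The $\ell$-part of the local degree of $E/K$ at $v$ is the index of $B\cap D_v$ in $D_v(\ell)\simeq\Z_\ell\times k_v^\times(\ell)$. This index is finite precisely when $B\cap D_v\neq 1$. By lemma~\ref{brauer} we have $V(B)=0$ if there is no such place, and otherwise
\begin{equation}\label{formula}
V(B)\simeq\mathcal C\big(A/(B\cdot D_v)\big)\otimes\chi_\ell^{-1}\neq 0\,.
\end{equation}

\emph{Proof of 2.} In \eqref{formula} the group $A$ acts on the functions by translation. A translation fixes the constant functions, so it is a scalar only if it is the identity. Locally constant functions separate points, hence this happens exactly for the elements of $B\cdot D_v$.
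\end{proof}

\subsection{Comparing two fields}

Let $L$ be a second global function field, with characteristic $\tilde p\neq\ell$ and constant field $\F_{\tilde q}$. Let $\Omega_K/K$ and $\Omega_L/L$ be $\ell$-admissible, and let $\sigma:\Gal(\Omega_K/K)\to\Gal(\Omega_L/L)$ be an isomorphism. We also write $\sigma:A_K\to A_L$ for the induced isomorphism of the abelianizations.

\begin{thm}\label{places}
The following holds:
\begin{enumerate}
\item There is a unique bijection $v\mapsto\tilde v$ from the places of $K$ to those of $L$ such that $\sigma(D_v)=D_{\tilde v}$. Moreover, we have $\chi_\ell\circ\sigma=\chi_\ell$.
\item We have $q=\tilde q$, and $\deg v=\deg\tilde v$ for every $v$.
\end{enumerate}
\end{thm}
\begin{proof}[Proof of 1.]
If $B\cap D_v\neq 1$, then $B^{\ell^n}\subseteq D_v$ for all large $n$, and theorem~\ref{V} gives $Z(B^{\ell^n})=D_v$. Every $D_v$ contains a subgroup isomorphic to $\Z_\ell$. So the decomposition groups are exactly the groups
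$$\bigcap_{n\geq 0}Z(B^{\ell^n})\,,\qquad\text{where $B\simeq\Z_\ell$ and $V(B)\neq 0$}\,.$$
This description is preserved by $\sigma$, and distinct places have distinct decomposition groups. Thus the bijection exists and is unique. By the second assertion of theorem~\ref{V}, the characters $\chi_\ell\circ\sigma$ and $\chi_\ell$ agree on every $D_v$, and hence on $A_K$.

\emph{Proof of 2.} Let $r$ be a prime number different from $p$ and $\tilde p$. By lemma~\ref{structure}, the isomorphism $\sigma$ multiplies the $r$-component of the degree by a unit of $\Z_r$. The degrees of the elements of $D_v(r)$ form the group $(\deg v)\Z_r$, so $\deg v$ and $\deg\tilde v$ have the same $r$-adic valuation. Comparing the torsion subgroups of $D_v(r)$ and $D_{\tilde v}(r)$, we see that $q^{\deg v}-1$ and $\tilde q^{\,\deg\tilde v}-1$ also have the same $r$-adic valuation.

For a fixed prime number $s$ and a fixed integer $b\geq 2$, the $s$-part of $b^d-1$ is $O(d)$. Applying this with $s\in\{p,\tilde p\}$ we get
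$$\deg v\cdot\log q+O\big(\log(2\deg v)\big)=\deg\tilde v\cdot\log\tilde q+O\big(\log(2\deg\tilde v)\big)\,.$$
The field $K$ has places of every sufficiently large degree. Take for $v$ a place whose degree is a large prime number $d$. Then $d$ divides $\deg\tilde v$, and the integers $(\deg\tilde v)/d$ converge to $\log q/\log\tilde q$ as $d$ tends to infinity. So $q$ is a power of $\tilde q$, and by symmetry $q=\tilde q$. In particular $p=\tilde p$. The above comparison of torsion subgroups now shows that $q^{\deg v}-1=q^{\deg\tilde v}-1$ for every $v$.
\end{proof}

\section{Reconstructing the field}\label{final}

\subsection{The case of an admissible extension}

The following statement is a more precise form of theorem~\ref{intro1}.

\begin{thm}\label{main}
In the situation of theorem~\ref{places}, there is a unique field isomorphism $\tau:K\to L$ which maps every place $v$ to $\tilde v$.
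\end{thm}
\begin{proof}
Uniqueness follows from lemma~\ref{unique}. By theorem~\ref{places} the two fields have the same characteristic $p$. By lemma~\ref{structure} there is a unit $u\in\hat\Z'$ such that $\deg\circ\,\sigma=u\cdot\deg$ on $A_K'$, where the degree is taken in $\hat\Z'$. Define
$$\alpha:A_K'\to A_L'\,,\qquad \alpha(a)=\sigma(a)^{1/u}\,.$$
This isomorphism preserves the degree, and it maps $D_v'$ onto $D_{\tilde v}'$.

In $D_v'\simeq\hat\Z'\times k_v^\times$, the group $K_v^\times/U_v$ consists of the elements whose degree lies in $(\deg v)\Z$, and $k_v^\times$ is the torsion subgroup. Since $\deg v=\deg\tilde v$, the map $\alpha$ induces isomorphisms
$$\alpha_v:K_v^\times/U_v\to L_{\tilde v}^\times/U_{\tilde v}$$
which preserve the valuations. They restrict to group isomorphisms $\psi_v:k_v^\times\to k_{\tilde v}^\times$. Their product is a topological isomorphism $\beta:J_K\to J_L$. The reciprocity maps carry $\beta$ to $\alpha$ on each local factor, and hence everywhere by continuity. In particular we have $\beta(R_K)=R_L$.

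Consider the group
$$H=\{f\in K^\times:\beta(f)\in L^\times\}\,.$$
The quotient $K^\times/H$ embeds in $R_L/L^\times$, which is a finite $p$-group by lemma~\ref{structure}. So $H$ has finite index, and it contains the $P$-th powers for some power $P>1$ of $p$. The restriction of $\beta$ to $H$ and the maps $\psi_v$ satisfy the assumptions of theorem~\ref{additive}. Thus there is a field embedding $\tau:K\to L$ which agrees with $\beta$ on $H$.

For $f\in K^\times$ we have $\beta(f)^P=\tau(f)^P$. Since $J_L$ has no $p$-torsion, we deduce that $\beta(f)=\tau(f)$, and in particular that $\beta(K^\times)\subseteq L^\times$. The same argument for $\sigma^{-1}$ gives the opposite inclusion, so $\tau$ is an isomorphism. Finally, we have $\ord_{\tilde v}\tau(f)=\ord_v f$ for every $f\in K^\times$, which means that $\tau$ maps $v$ to $\tilde v$.
\end{proof}

\subsection{The case of the solvable tower}

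For a field isomorphism $\tau$ we write $\tau_*(g)=\tau g\tau^{-1}$.

\begin{proof}[Proof of theorem~\ref{intro2}]
\emph{The case $m=1$.} The extension $K^{(2)}/K$ is $\ell$-admissible for every $\ell\neq p$, and we have $A_K=G_K^{\ab}$. The same holds for $L$. Theorem~\ref{main} provides an isomorphism $K\to L$ mapping $v$ to $\tilde v$, and we extend it to an isomorphism $\tau:K^{\ab}\to L^{\ab}$. The automorphism $\rho=\tau_*^{-1}\circ\sigma$ of $G_K^{\ab}$ maps each $D_v$ to itself. We have to show that $\rho$ is the identity.

By theorem~\ref{places} we have $\chi_\ell\circ\rho=\chi_\ell$ for every $\ell\neq p$. Since $\chi_\ell(a)\equiv q^{\deg a}\pmod \ell$, the degrees of $a$ and $\rho(a)$ are congruent modulo the multiplicative order of $(q\bmod\ell)$. By Zsigmondy's theorem \cite{Zsigmondy}, every integer greater than $6$ is the order of $q$ modulo some prime number. Hence $\deg\circ\,\rho=\deg$.

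If $U$ is an open subgroup of $G_K^{\ab}$, then $U$ and $\rho(U)$ contain the same groups $D_v$. The same places thus split completely in their fixed fields, and so $\rho(U)=U$. Let $Q$ be a finite quotient of $G_K^{\ab}$ of exponent $n$, and let $Q_1$ be the image of $G_K^{\ab}$ in $Q\times\Z/n$, where the second component is the degree. Then $\rho$ induces an automorphism of the finite abelian group $Q_1$ that preserves every subgroup. Such an automorphism is the $k$-th power map for some integer $k$. As $\rho$ preserves the degree, we have $k\equiv 1\pmod n$. So $\rho$ is the identity on $Q$, and therefore on $G_K^{\ab}$.

\emph{The case $m\geq 2$.} Let $E\subseteq K^{(m-1)}$ be a finite Galois extension of $K$. The isomorphism $\sigma$ preserves the derived series, so it maps $\Gal(K^{(m+1)}/E)$ onto $\Gal(L^{(m+1)}/\tilde E)$ for some finite Galois extension $\tilde E\subseteq L^{(m-1)}$ of $L$. We have $E^{(2)}\subseteq K^{(m+1)}$, and similarly for $\tilde E$. Hence $\sigma$ induces an isomorphism $G_E^2\to G_{\tilde E}^2$. By the previous case there is an isomorphism $\tau_E:E\to\tilde E$ which induces the same map $G_E^{\ab}\to G_{\tilde E}^{\ab}$ as $\sigma$.

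Let $E\subseteq E_1$ be two such fields, and let $w$ be a place of $E_1$ above the place $v$ of $E$. The image of $D_w$ in $G_E^{\ab}$ is an open subgroup of $D_v$, and by theorem~\ref{CFT} it lies in no other decomposition group. So the bijections of places given by $\sigma$ commute with restriction, and lemma~\ref{unique} shows that $\tau_{E_1}$ extends $\tau_E$. Similarly, conjugation by $g\in G_K^{m+1}$ maps $D_v$ to $D_{gv}$. Hence $\tau_E\circ g$ and $\sigma(g)\circ\tau_E$ have the same effect on the places of $E$, and they are equal by lemma~\ref{unique}.

The maps $\tau_E$ thus define an isomorphism $K^{(m-1)}\to L^{(m-1)}$, which we extend to an isomorphism $\tau:K^{(m)}\to L^{(m)}$. Consider the automorphism $\rho=\tau_*^{-1}\circ\sigma$ of $G_K^m$. For every $E$ as above it induces an automorphism of $\Gal(E^{\ab}/K)$ which is the identity on the subgroup $G_E^{\ab}$ and on the quotient $\Gal(E/K)$. Such an automorphism is given by a $1$-cocycle of $\Gal(E/K)$ with values in $G_E^{\ab}$, and it is inner if the cocycle is a coboundary. By theorem~\ref{CFT} there is an exact sequence
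$$0\to C_E\to G_E^{\ab}\to\hat\Z/\Z\to 0\,.$$
The last group is uniquely divisible, and $H^1(\Gal(E/K),C_E)=0$. Hence $H^1(\Gal(E/K),G_E^{\ab})=0$, and $\rho$ is inner on $\Gal(E^{\ab}/K)$.

The group $G_K^m$ is the inverse limit of the groups $\Gal(E^{\ab}/K)$. By compactness, $\rho$ is the conjugation by some $g\in G_K^m$. Then $\tau\circ g$ has the required property.

\emph{Uniqueness.} Let $m\geq 1$, and let $\tau$ be as in the statement. For every finite Galois extension $E\subseteq K^{(m-1)}$ of $K$, the restriction of $\tau$ to $E$ induces the same map on $G_E^{\ab}$ as $\sigma$. Its effect on the places of $E$ is therefore prescribed, and we conclude by lemma~\ref{unique}.
\end{proof}

We end with some examples concerning the size of the Galois group in theorem~\ref{intro1}.

\begin{rem}
The maximal metabelian quotient of $G_K$ of order prime to $p$ determines $K$.
\end{rem}
\begin{proof}
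The characteristic is the only prime number that does not divide the order of this group. Take $\ell=2$ if $p$ is odd, and $\ell=7$ if $p=2$. Then $[K(\mu_\ell):K]$ is prime to $p$, so the corresponding extension of $K$ is $\ell$-admissible.
\end{proof}

The Kummer extension in the definition of admissibility cannot be omitted. Indeed, by \cite{dSS} the fields $\F_p(t)$ and $\F_{p^p}(t)$ have isomorphic groups $G^1$. Nor is it enough to extract roots of the elements of $K$:

\begin{rem}
Let $M$ be the field generated over $K$ by all $n$-th roots of all elements of $K$, for every $n$ prime to $p$. Then the isomorphism class of $\Gal(M/K)$ depends only on $q$.
\end{rem}
\begin{proof}
The field $M$ contains $K\bar\F_q$. By Hilbert's theorem 90 for $\bar\F_q/\F_q$, an element of $K^\times$ is an $n$-th power in $K\bar\F_q$ only if it lies in $\F_q^\times K^{\times n}$. Kummer theory then gives
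$$\Gal(M/K\bar\F_q)\simeq\Hom\big(K^\times/\F_q^\times,\varprojlim\mu_n\big)\,.$$
The group $K^\times/\F_q^\times$ is free abelian of countably infinite rank. So $\Gal(M/K)$ is the semidirect product of a countable power of $\hat\Z'$ by $\hat\Z$, where a generator of $\hat\Z$ acts as multiplication by $q$.
\end{proof}

\end{document}
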